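\documentclass[12pt,oneside]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}

\title{The classification of isotopy classes of symplectic curves of degree at most five in $\CP^2$ via the algebraicity of degree three Hurwitz curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every symplectic curve of degree at most five in $\CP^2$, with arbitrary complex singularities and any number of components, is equisingularly isotopic to an algebraic curve. Its isotopy class is determined by its combinatorial type. We also prove algebraicity for all sextics with a point of multiplicity at least three, and for a class of curves in every degree. In the opposite direction, we construct an irreducible symplectic curve of degree seven that is not isotopic to any algebraic curve. The main tool is a realization theorem for representations of punctured sphere groups in the modular group. It also shows that every degree three simple Hurwitz curve in a Hirzebruch surface is isotopic to an algebraic curve.
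\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we study when a singular symplectic curve in $\CP^2$ can be deformed to an algebraic curve without changing its singularities. Datta~\cite{Dat} showed that this is always possible for cubics with singularities of the form $w^2=z^n$, and that the numbers of singularities of each type determine the isotopy class. His proof classifies the factorizations of the full twist $\Delta^2$ into powers of positive half-twists in the braid group $B_3$. We extend the classification to all curves of degree at most five, with no restriction on the singularities. We also prove that such factorizations of every power $\Delta^{2N}$ are algebraic.

Beyond degree three, the earlier results known to us restrict the genus or the singularities. Algebraicity holds for smooth curves of degree at most $17$ (Siebert--Tian~\cite{ST}), for irreducible nodal curves of genus at most four (Shevchishin~\cite{She}), and for rational curves with nodes and few ordinary cusps (Francisco~\cite{Fra}). The closest results are those of Golla--Starkston~\cite{GS}, for rational cuspidal curves and unions of lines and conics of degree at most five, and of Golla--K\"utle~\cite{GK}, for rational cuspidal curves of degrees six and seven. In $B_3$, the factorizations of $\Delta^{2N}$ into half-twists were classified by Moishezon--Livn\'e~\cite{Moi}. For more general factors, Kharlamov--Kulikov~\cite{KK} and Zhang~\cite{Zha} obtained classifications after stabilization.

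\subsection{Summary of the main results}

Symplectic curves may be reducible, their singularities are modelled on reduced complex curve germs, and all isotopies are equisingular. Precise definitions are in Section~\ref{sback}. The \emph{combinatorial type} of a curve records the degrees of its components, the topological types of its singular points, and the component containing each local branch.

Our first result resolves the isotopy problem in degree at most five.

\begin{theorem}\label{tfive}
Every symplectic curve of degree at most five in $\CP^2$ is symplectically isotopic to an algebraic curve. Two such curves are symplectically isotopic if and only if they have the same combinatorial type.
\end{theorem}

The smooth case of the first assertion is known, and the second assertion follows from the first by Degtyarev's classification of algebraic quintics~\cite{Deg1}. The singular case is contained in our second result.

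\begin{theorem}\label{tmult}
Let $C\subseteq\CP^2$ be a symplectic curve of degree $d$, and let $p\in C$ have multiplicity $m$. Then $C$ is symplectically isotopic to an algebraic curve in each of the following cases:
\begin{description}
\item[(i)] $m\geq d-2$.
\item[(ii)] $m=d-3$ and $d\leq6$.
\item[(iii)] $m=d-3$, no component of degree one passes through $p$, each line in the tangent cone at $p$ has multiplicity at most two, and every other singular point is a double point or a triple point with at least two distinct tangents.
\end{description}
\end{theorem}

The bound $d\leq 6$ in \textbf{(ii)} is sharp. We say that a singularity has type $(a,b)$ if it has the topological type of $w^a=z^b$.

\begin{theorem}\label{tseptic}
There is an irreducible symplectic curve of degree seven, with three singular points of types $(4,5)$, $(3,5)$ and $(3,5)$, that is not symplectically isotopic to an algebraic curve. For each $d\geq7$, there is a symplectic curve of degree $d$ with a point of multiplicity $d-3$ that is not symplectically isotopic to an algebraic curve.
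\end{theorem}

The smallest irreducible non-algebraic example that we know of in the literature is Orevkov's curve of degree eight~\cite[Theorem 8.1]{GS}. By the theorems above, the least degree of a non-algebraic symplectic curve is six or seven. We do not decide between the two, since we do not treat sextics all of whose singularities are double points.

Projection from a point of multiplicity $d-3$ has degree three. The next result is the simplest case of our theorem on degree three projections. The case $N=1$ is \cite[Theorem 1.3]{Dat}.

\begin{theorem}\label{thirz}
For every $N\geq1$, every degree three simple Hurwitz curve in the Hirzebruch surface $\FF_N$ is isotopic, through simple Hurwitz curves, to an algebraic curve.
\end{theorem}

We record the consequence for the braid group.

\begin{corollary}\label{cbraid}
Let $N\geq 1$. Every factorization of $\Delta^{2N}\in B_3$ into positive powers of positive half-twists is Hurwitz equivalent to the braid monodromy of an algebraic curve in $\FF_N$, and has at least $N+2$ factors. The Hurwitz equivalence classes with exactly $N+2$ factors correspond bijectively to isotopy classes of connected trivalent graphs with $2N$ vertices in the oriented sphere. The exponents of the factors are the lengths of the faces.
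\end{corollary}

Here Hurwitz equivalence includes global conjugation. For $N=1$ there are two such graphs, with face lengths $(2,2,2)$ and $(4,1,1)$. This recovers the constraints on singularities in \cite[Theorem 1.2]{Dat}.

\subsection{Outline of the paper}

Section~\ref{sback} contains definitions and classical facts. In Section~\ref{srep}, we prove the realization theorem for the modular group. In Section~\ref{shurwitz}, we apply it to Hurwitz curves, and prove Theorem~\ref{thirz} and Corollary~\ref{cbraid}. In Section~\ref{splane}, we prove Theorems~\ref{tfive} and~\ref{tmult}. In Section~\ref{sseptic}, we prove Theorem~\ref{tseptic}.

\section{Background and motivation}\label{sback}

In this section, we fix our conventions on curves (Subsection~\ref{sscurves}) and recall how a curve of degree three over the sphere is encoded by a map to the upper half-plane (Subsection~\ref{ssmodular}). Nothing in this section is new.

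\subsection{Symplectic curves and Hurwitz curves}\label{sscurves}

\begin{definition}
A \emph{curve} in an oriented $4$-manifold is a compact subset covered by smooth oriented $\CC^2$-valued charts in which it is a reduced complex curve. The charts must orient its smooth part consistently. An \emph{isotopy} is a family $C_t$ in which, locally in $t$, the charts and holomorphic parametrizations of the branches depend smoothly on $t$, and the singular points move smoothly and keep their topological types. We allow concatenations.

A curve or isotopy in $\CP^2$ is \emph{symplectic} if the complex structures of its charts are tamed by the Fubini--Study form $\omega$.
\end{definition}

At smooth points, this just says that $\omega$ is positive on the curve. Algebraic curves are symplectic, and so are the singular symplectic curves of~\cite{GS}, which are defined using Darboux charts.

Let $S=\CP^1$ and $N\geq1$. We write $\FF_N=L\cup E$, where $L$ is the total space of $\OO(N)$ and $E$ is the section at infinity, and we denote the ruling by $\pi:\FF_N\to S$. We use $x$ for a local coordinate on $S$ and $y$ for a linear coordinate on the fibers of $L$. An oriented chart $(z,w)$ is \emph{fibered} if $z$ is the pullback of a smooth oriented coordinate on $S$.

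\begin{definition}
A \emph{Hurwitz curve} is a curve $C\subseteq\FF_N$, not containing $E$, whose charts are fibered and are holomorphic near the points of $E$. A fiber is \emph{ordinary} if it meets $C$ only transversally, at smooth points outside $E$. The other fibers, including those contained in $C$, are \emph{special}. They lie over a finite set $Z\subseteq S$. The \emph{fiber degree} of $C$ is its number of points in an ordinary fiber. We call $C$ \emph{normal} if it is holomorphic over a neighborhood of $Z$.

A family $C_t$ of Hurwitz curves is a \emph{Hurwitz isotopy} if $C_t\cup E$ is an isotopy with charts of this kind. It is \emph{strict} if it remains an isotopy when the special fibers are added.
\end{definition}

A \emph{degree three simple Hurwitz curve} is a Hurwitz curve of fiber degree three that is disjoint from $E$ and whose singular points and vertical tangencies are given by $w^2=z^n$, $n\geq1$, in fibered charts.

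Contracting $E\subseteq\FF_1$ to $o=[0:0:1]$ turns Hurwitz curves and Hurwitz isotopies in $\FF_1$ into curves and isotopies in $\CP^2$ that are holomorphic near $o$. We use the same letter for a curve and its image. If the image has degree $d$ and multiplicity $m$ at $o$, then the fiber degree is $d-m$.

\subsection{The modular group and curves of fiber degree three}\label{ssmodular}

Let $\Gamma=\mathrm{PSL}_2(\ZZ)$ act on the upper half-plane $\HH$, and let $j:\HH\to\CC$ be the modular function. Let $e_1(\tau),e_2(\tau),e_3(\tau)$ be the values at the half-periods of the Weierstrass function of $\ZZ+\tau\ZZ$. The group $\Gamma$ permutes the forms $e_i\,d\tau$.

The map sending a nonzero tangent vector $u$ at $\tau$ to $\{e_i(\tau)\,d\tau(u)\}$ is a regular holomorphic $\Gamma$-covering of the space of unordered triples of distinct complex numbers with sum zero. This is the uniformization of elliptic curves. The resulting homomorphism $B_3\to\Gamma$ has kernel $\langle\Delta^2\rangle$ and sends positive half-twists to conjugates of $\tau\mapsto\tau+1$.

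Over $S\setminus Z$, a Hurwitz curve of fiber degree three therefore has roots
\begin{equation}\label{eroots}
y_i=c+e_i(f)\,d\tau(u),\qquad i=1,2,3.
\end{equation}
Here $c$ is a smooth section of $L$. The smooth map $f$ goes from the universal cover of $S\setminus Z$ to $\HH$, and is equivariant for a homomorphism $\rho:\pi_1(S\setminus Z)\to\Gamma$, the \emph{monodromy} of the curve. Finally, $u$ is a nowhere vanishing section of the line bundle $L\otimes f^*T\HH$ on $S\setminus Z$. The curve is holomorphic exactly where $c$, $f$ and $u$ are.

\begin{definition}
Let $\rho:\pi_1(S\setminus Z)\to\Gamma$ be a homomorphism, and let $g$ be the image of a small positive loop around $z\in Z$. The point $z$ is \emph{trivial} if $g=1$, \emph{parabolic of width $n\geq1$} if $g$ is conjugate to $\tau\mapsto\tau+n$, and \emph{elliptic} if $g$ has order two or three. A point of order three has \emph{weight} $\kappa\in\{1,2\}$ if $g$ is a rotation through $2\pi\kappa/3$.
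\end{definition}

We will use the following local facts~\cite{Kod}. Suppose that an equivariant map $f$ is holomorphic near $z$, and center $x$ at $z$. Then $z$ is trivial, elliptic or parabolic. In the first two cases, $f$ extends to an $\HH$-valued holomorphic function of $x^{1/6}$. In the last case, after conjugation, $f-\frac{n}{2\pi i}\log x$ extends holomorphically over $x=0$.

\section{The holomorphic realization of representations in the modular group}\label{srep}

In this section, we give conditions under which a homomorphism $\rho$ admits a holomorphic equivariant map once the points of $Z$ are allowed to move. Simplifying the preimage of a system of arcs is a classical technique for deforming maps of surfaces to branched coverings; see Edmonds~\cite{Edm}. Related graphs are used for genus one Lefschetz fibrations in~\cite{KMMW}, and for algebraic trigonal curves in~\cite{Ore,Deg2}.

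\begin{definition}
The homomorphism $\rho$ is \emph{realizable} if there are an orientation-preserving homeomorphism $h$ of $S$ and a holomorphic map from the universal cover of $S\setminus h(Z)$ to $\HH$ that is equivariant for $\rho\circ h_*^{-1}$.
\end{definition}

\begin{theorem}\label{treal}
Suppose that every point of $Z$ is trivial, parabolic or elliptic. Then $\rho$ is realizable in each of the following cases:
\begin{description}
\item[(i)] There is a parabolic point, there are at most two points of order two, and the points of order three have total weight at most three.
\item[(ii)] There is no parabolic point, and there are at most three elliptic points.
\end{description}
\end{theorem}

\begin{proof}
We may delete the trivial points from $Z$. In case \textbf{(ii)}, the image of $\rho$ is generated by elements $g_1,g_2$ such that $g_1$, $g_2$ and $g_1g_2$ have finite order. Such a group fixes a vertex of the tree of $\Gamma=\ZZ/2*\ZZ/3$ by \cite[I.6.5]{Ser}. It is therefore finite, and a constant map is equivariant. We now assume \textbf{(i)}.

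\smallskip
\emph{Step 1: pulling back the Farey tessellation.} The translates of the imaginary axis under $\Gamma$ divide $\HH$ into ideal triangles. The fixed points of order two are the midpoints of the edges. Those of order three are the centers of the triangles, and each triangle has stabilizer $\ZZ/3$.

Call a smooth equivariant map $f$ \emph{admissible} if it is transverse to all edges and has the following form near each point of $Z$:
\begin{itemize}
\item $\frac{n}{2\pi i}\log x$, after conjugation, at a parabolic point of width $n$;
\item $x^{1/2}$ at a point of order two, and $x^{\kappa/3}$ at a point of weight $\kappa$, in a disk coordinate on $\HH$ centered at the fixed point.
\end{itemize}
Admissible maps exist, because equivariant maps are sections of a bundle with contractible fiber.

The preimage of the edges descends to a properly embedded $1$-manifold $\Lambda\subseteq S\setminus Z$ with finitely many components. It has $n$ ends at a parabolic point of width $n$, one end at a point of order two, and no other ends. Call a component \emph{good} if it has a parabolic end, and \emph{bad} otherwise. A bad component is a circle or an arc joining the two points of order two. Choose $f$ with as few bad components as possible.

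Cutting $S$ along the closure of $\Lambda$ gives compact planar surfaces, which we call \emph{regions}. The points of order three lie in their interiors. A boundary circle of a region either comes from a bad component, or is \emph{polygonal}. In the latter case it consists of good arcs and has $k\geq1$ \emph{corners} at parabolic points. The part between consecutive corners is a \emph{side}. It is either an arc with two parabolic ends, or an arc to a point of order two traversed out and back.

A branch of $f$ maps the interior of a region $R$ (with $Z$ removed) into one triangle $T$, and maps each side into an edge of $T$. Walk along a polygonal boundary circle with $R$ on the left. By the local form of $f$, at each corner the image passes to the next edge of $T$ in counterclockwise order. In particular, the monodromy along a circle with $k$ corners is the rotation of $T$ through $2\pi k/3$.

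\smallskip
\emph{Step 2: there are no bad components.} Otherwise, follow a generic path from a parabolic point until it first meets a bad component $B$. The last region $R$ that it crosses is adjacent to $B$ and has a polygonal boundary circle. Join $B$ to a good arc of this circle by an embedded arc $\alpha\subseteq R\setminus Z$. Let the end of $\alpha$ spiral in a collar of the circle past zero, one or two corners. By Step 1, for one of these choices a branch of $f$ along $\alpha$ sends both endpoints to the same edge $I$.

Take a thin band around a slight extension of $\alpha$. The map $f$ sends it into the interior of the union of the two triangles adjacent to $I$. Identify this open set with $\mathbb{R}^2$ so that $I$ is an axis. By changing the transverse coordinate of $f$ inside the band, we obtain an admissible map for which $\Lambda$ is replaced by its band sum along $\alpha$.

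If $B$ is a circle, it is absorbed into the good arc. If $B$ is an arc, it uses both points of order two, so the good arc has two parabolic ends and the band sum consists of two good arcs. Both cases contradict minimality.

\smallskip
\emph{Step 3: a new map on $\Lambda$.} A branch of $f$ maps a good arc into an edge $I$. By transversality, we can orient the arc and $I$ so that their left sides correspond. Since $f$ is conformal near the ends of the arc, its restriction to the arc is increasing there. Hence there is an increasing homeomorphism $f_1$ from the arc onto $I$, or onto half of $I$, with the same limits at the ends. Define $f_1$ equivariantly in this way over all of $\Lambda$. It maps each side of a region homeomorphically onto an edge of the corresponding triangle.

\smallskip
\emph{Step 4: extension over a region.} Let the boundary circles of $R$ have $k_1,\dots,k_r$ corners, and put $k=\sum k_i\geq1$. Let the points of order three in $R$ have weights $\kappa_1,\dots,\kappa_s$, and put $\kappa=\sum\kappa_i\leq3$. The monodromy on $R\setminus Z$ takes values in $\ZZ/3$, so $k\equiv\kappa\pmod 3$. Thus $k-\kappa$ is a \emph{nonnegative} multiple of three.

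Identify $T$, together with its edges and ideal vertices, with the closed unit disk so that its stabilizer acts by cube roots of unity. Then $f_1^3:\partial R\to S^1$ is single-valued, and is a covering of degree $k_i$ on the $i$th circle.

Choose a rational function $g$ with poles of orders $k_1,\dots,k_r$, zeros of orders $\kappa_1,\dots,\kappa_s$, and one further zero of order $k-\kappa$ if $k>\kappa$. After dividing $g$ by a large constant, the set $\{|g|\leq1\}$ is a sphere with $r$ holes, and $g$ has degree $k_i$ on its $i$th boundary circle. There is therefore an orientation-preserving homeomorphism $\phi:R\to\{|g|\leq1\}$ that takes the points of order three to the corresponding zeros and satisfies $g\circ\phi=f_1^3$ on $\partial R$.

The multivalued map $(g\circ\phi)^{1/3}$ has no monodromy around the further zero. It has the same monodromy as $f$ along the boundary circles and around the points of order three. These loops generate $H_1(R\setminus Z)$ because $R$ is planar, so the two monodromies agree.

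On each boundary circle, $(g\circ\phi)^{1/3}$ differs from $f_1$ by a constant cube root of unity. Twisting $\phi$ in a collar, by a deck transformation of the covering $f_1^3$ of that circle, changes this constant by any desired cube root of unity. So we may assume that all the constants are $1$. We then extend $f_1$ over $R$ by $(g\circ\phi)^{1/3}$.

\smallskip
We now have a continuous $\rho$-equivariant map $f_1$. The two sides of each arc of $\Lambda$ go to different triangles. Hence $j\circ f_1$ extends to a continuous finite-to-one map $S\to\CP^1$ that is an orientation-preserving local homeomorphism outside a finite set. It is thus a branched covering. By the Riemann existence theorem, there is an orientation-preserving homeomorphism $h$ of $S$ such that $j\circ f_1\circ h^{-1}$ is holomorphic. Its continuous lift $f_1\circ h^{-1}$ is then holomorphic too.
\end{proof}

\section{The algebraicity of Hurwitz curves in Hirzebruch surfaces}\label{shurwitz}

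In this section, we convert a holomorphic equivariant map into an isotopy to an algebraic curve (Subsection~\ref{ssalg}). We allow the curve to meet $E$ and to contain fibers, as Section~\ref{splane} requires. We then specialize to simple Hurwitz curves (Subsection~\ref{sssimple}).

\subsection{Hurwitz curves with realizable monodromy}\label{ssalg}

We begin by making the curve holomorphic near its special fibers.

\begin{lemma}\label{lnormal}
Every Hurwitz curve is strictly isotopic to a normal one.
\end{lemma}

\begin{proof}
Let $q\notin E$ be a point where a non-vertical branch meets a special fiber. In holomorphic coordinates $(x,y)$ centered at $q$, the curve is $\psi(D)$, where $D$ is a complex curve germ and $\psi$ is a germ of a diffeomorphism preserving the fibration and both orientations. Rescaling joins $\psi$ to its linear part, which is block triangular with diagonal blocks of positive determinant. So there is a path $\psi_t$ of such germs from $\psi$ to the identity.

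Multiply the vector field generating $\psi_t\psi^{-1}$ by a cutoff function of $x$ with small support. Apply its flow to the sheets through $q$ only. The field vanishes at $q$, so if the support is small enough, these sheets stay near $q$ and miss the other sheets. This is a strict isotopy that makes the curve holomorphic near $q$. We repeat it for each $q$.
\end{proof}

The following is the main result of this section.

\begin{theorem}\label{talg}
Let $C\subseteq\FF_N$ be a normal Hurwitz curve. Suppose that its fiber degree is at most two, or that its fiber degree is three and its monodromy is realizable. Then $C$ is strictly isotopic to an algebraic curve.
\end{theorem}

\begin{proof}
Fibers contained in $C$ are carried along in each step. Assume first that the fiber degree is three.

\smallskip
\emph{Step 1: moving the special fibers.} The homeomorphism $h$ in the definition of realizability is isotopic to the identity. Smooth the resulting motion of $Z$, and extend it to a smooth isotopy $h_t$ of $S$ that starts at the identity and is holomorphic near $Z$. Then $h_1$ is isotopic to $h$ relative to $Z$. Lift $h_t$ to fiberwise linear diffeomorphisms of $L$ that are holomorphic near the fibers over $Z$, and apply them to $C$. We may now assume that $C$ is given by data $(c_0,f_0,u_0)$ as in~\eqref{eroots}, and that there is a holomorphic map $f_1$ with the same monodromy as $f_0$.

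\smallskip
\emph{Step 2: interpolation near a point of $Z$.} Choose a coordinate $\zeta$ on $\HH$, with values in the half-plane or the disk, in which the local monodromy is a translation or a rotation. In this coordinate put $f_t=(1-t)f_0+tf_1$, and define $u_t$ by $d\zeta(u_t)=d\zeta(u_0)$. Both are holomorphic and equivariant. Put $Y_i^t=e_i(f_t)\,d\tau(u_t)$.

We claim that the $Y_i^t$ are meromorphic in $x^{1/6}$ and that the orders of their differences do not depend on $t$. If the local monodromy has finite order, then $f_t$ extends to $x=0$ with a value in $\HH$, where the $e_i$ are distinct. In the parabolic case, the $e_i$ are holomorphic functions of $\exp(\pi i\tau)$, and $\exp(\pi if_t)$ is $x^{n/2}$ times a unit. In both cases the claim follows, because the roots of $C$ are meromorphic in $x^{1/6}$.

\smallskip
\emph{Step 3: controlling the poles.} We next choose meromorphic functions $c_t$, starting from $c_0$, such that the pole orders of $y_i^t=c_t+Y_i^t$ are constant. We assign pole order zero to a bounded root. Let $\mu$ be the least pole order of a root $y_i^0$, and let $I$ be the set of indices attaining it. This set is invariant under monodromy. As a first choice, take $c_t$ so that the mean of the $y_i^t$ with $i\in I$ is constant in $t$.

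By Step 2, the roots indexed by $I$ keep pole order at most $\mu$. For $i\notin I$, the pole order of $y_i^t$ is then that of its difference with a root indexed by $I$, and is constant. It remains, when $\mu>0$, to keep the coefficient $\alpha_i(t)$ of $x^{-\mu}$ in $y_i^t$ nonzero for $i\in I$.

If $\mu$ is not an integer, monodromy takes $y_i^t$ to a root whose coefficient is $e^{-2\pi\sqrt{-1}\mu}\alpha_i(t)$. The difference of these two roots has pole order $\mu$ at $t=0$, hence for all $t$, so $\alpha_i(t)\neq0$. If $\mu$ is an integer, we add $b(t)x^{-\mu}$ to $c_t$, where $b(0)=0$ and the path $b$ is in general position, so that $b(t)\neq-\alpha_i(t)$ for all $t$ and $i\in I$.

The orders of the differences and the pole orders determine which roots meet over $x=0$ and whether they meet on $E$. They also determine the Puiseux exponents of the branches, and all intersection numbers among the branches, the fiber and $E$. So the local family is strict.

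\smallskip
\emph{Step 4: the global isotopy.} Since $\HH$ is contractible, the local families $f_t$ extend to an equivariant homotopy from $f_0$ to $f_1$. Extend $u_t$ by the homotopy lifting property and $c_t$ by cutoff functions, starting from $u_0$ and $c_0$. Formula~\eqref{eroots} gives a strict isotopy from $C$ to the curve with data $(c_1,f_1,u_1)$.

The bundle $L\otimes f_1^*T\HH$ is holomorphic. The form $\bar\partial u_1/u_1$ vanishes near $Z$, and so is smooth on $S$. As $H^1(S,\OO)=H^1(S,\OO(N))=0$, there are a smooth function $\varphi$ and a smooth section $\beta$ of $L$ on $S$ with
\[
\bar\partial\varphi=-\bar\partial u_1/u_1,\qquad \bar\partial\beta=-\bar\partial(e^{\varphi}c_1).
\]
The right sides are computed on $S\setminus Z$ and extended by zero. Both $\varphi$ and $\beta$ are holomorphic near $Z$. The maps $y\mapsto e^{t\varphi}y+t\beta$ therefore give a strict isotopy. The final curve is holomorphic everywhere, hence algebraic.

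For fiber degree two, only the last paragraph is needed, with $c_1$ the mean of the roots and $u_1=\pm(y_1-y_2)$. For fiber degree one we take $\varphi=0$. A curve of fiber degree zero is a union of fibers.
\end{proof}

\subsection{Factorizations of $\Delta^{2N}$ into powers of positive half-twists}\label{sssimple}

\begin{proof}[Proof of Theorem~\ref{thirz}]
By Lemma~\ref{lnormal}, we may assume that the curve is normal. A point $w^2=z^n$ gives a parabolic point of width $n$. The widths add up to the exponent sum $6N$ of $\Delta^{2N}$, so there is at least one such point. Theorem~\ref{treal}\textbf{(i)} and Theorem~\ref{talg} now apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cbraid}]
Every such factorization is the braid monodromy of a simple Hurwitz curve in $\FF_N$ (Moishezon; see \cite[Theorem 3.1]{KK}). Strict isotopies preserve its Hurwitz class, so we may take the curve to be algebraic.

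If there are $k$ factors, the rational function $j\circ f$ has $k$ poles and degree $6N$. Its local degrees are divisible by three over $0$ and by two over $1728$. The Riemann--Hurwitz formula gives
\[
12N-2\geq 4N+3N+(6N-k),
\]
that is, $k\geq N+2$. Equality holds exactly when $S\setminus Z\to\HH/\Gamma$ is an orbifold covering. In that case, the image $G$ of $\rho$ is a torsion-free subgroup of genus zero and index $6N$, and $S\setminus Z\cong\HH/G$. The factors map to a geometric generating system of $G=\pi_1(\HH/G)$, with one loop around each puncture.

Any two such systems differ by Hurwitz moves and conjugation. A conjugate of $\tau\mapsto\tau+n$ has a unique lift to $B_3$ that is an $n$th power of a positive half-twist. Hence the conjugacy class of $G$, which is a Hurwitz invariant, determines the Hurwitz class. Conversely, for any such $G$, the lifts of a geometric generating system have a central product of exponent sum $6N$, which must be $\Delta^{2N}$.

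Finally, conjugacy classes of these subgroups correspond to the stated trivalent graphs, with cusp widths equal to face lengths; see \cite[Section 2]{Deg2}.
\end{proof}

\section{The isotopy classification of symplectic curves in $\CP^2$}\label{splane}

In this section, we project a symplectic curve from one of its own points (Subsection~\ref{sspencil}). We then bound the number of elliptic fibers of the projection (Subsection~\ref{sselliptic}) and deduce the main results (Subsection~\ref{ssproofs}).

\subsection{The projection of a symplectic curve from one of its points}\label{sspencil}

For a center outside the curve, the passage between symplectic and Hurwitz curves is standard; see \cite[Section 4]{KK}. We give the details because our center may be a singular point. Let $R_\varepsilon[z_0:z_1:z_2]=[z_0:z_1:\varepsilon z_2]$ and $\omega_\varepsilon=R_\varepsilon^*\omega$.

\begin{lemma}\label{lrescale}
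A Hurwitz isotopy $B_t$ in $\FF_1$, viewed in $\CP^2$, is symplectic for $\omega_\varepsilon$ for all small $\varepsilon>0$. Equivalently, $R_\varepsilon(B_t)$ is a symplectic isotopy.
\end{lemma}

\begin{proof}
Near $o$ the curves are holomorphic and $\omega_\varepsilon$ is K\"ahler. Outside a neighborhood of $o$, we have $\omega_\varepsilon=\pi^*\omega_S+\varepsilon^2\sigma+O(\varepsilon^4)$, where $\omega_S$ is an area form on $S$ and $\sigma$ is positive on the fibers. Let $J$ be the complex structure of a fibered chart. Then $\pi^*\omega_S(v,Jv)\geq0$, with equality only for vertical $v$, and $\sigma(v,Jv)>0$ for nonzero vertical $v$. By compactness, $\omega_\varepsilon$ tames all the charts, slightly shrunk, for small $\varepsilon$.
\end{proof}

We use two theorems of Gromov~\cite{Gro}; see also~\cite{McD,MS}. First, let $J$ be a tame almost complex structure on $\CP^2$ that is integrable near $p$. Then the proper transforms of the $J$-holomorphic lines through $p$ are the fibers of a smooth sphere bundle from the blow-up at $p$ to its exceptional curve. Second, the symplectomorphism group of $(\CP^2,\omega)$ is connected.

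\begin{proposition}\label{ppencil}
Let $C\subseteq\CP^2$ be a symplectic curve and let $p\in C$. There is a Hurwitz curve $B\subseteq\FF_1$ such that, for all small $\varepsilon$, a symplectic isotopy takes $C$ to $R_\varepsilon(B)$ and $p$ to $o$.
\end{proposition}

\begin{proof}
\emph{Step 1: the pencil.} Choose a tame $J$ that makes $C$ holomorphic and agrees with the given charts near $p$ and the singular points. Let $X$ be the blow-up at $p$, with exceptional curve $E$, fibration $\pi:X\to E$, and proper transform $\widetilde C$. Call $q\in\widetilde C$ \emph{critical} if it is singular, lies on $E$, or is a tangency of a non-vertical branch with a fiber. At other points, $\widetilde C$ is either vertical or positively transverse to the fibers.

We claim that at a critical point there are coordinates $(z,w)$ in which $\widetilde C$ is a complex curve, and an oriented coordinate on the base, such that $\pi=z+\eta$ with the following properties. Put $r=|(z,w)|$. Then $\eta=O(r^2)$, the function $\eta$ vanishes on $E$ and on any vertical branch, and $\eta=O(|t|^kr)$ on each other branch $t\mapsto(t^k,w(t))$.

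If $q$ is singular or lies on $E$, choose $J$-holomorphic coordinates in which the fiber is $z=0$, and in which $E$ is $w=0$ if $q\in E$. Parametrize the base by the disk $w=0$. Then $\eta$ vanishes on both axes, so $\eta=O(|z||w|)$, as required.

Otherwise, choose smooth coordinates $(\pi,w)$ that are complex linear at $q$. Distinct smooth $J$-holomorphic germs have contact of finite order, with holomorphic leading term~\cite[Appendix E]{MS}. So, after rescaling $w$, the curve is a graph $\pi=w^k+\eta(w)$ with $\eta=O(|w|^{k+1})$. We put $z=\pi-\eta$. This proves the claim.

Along a non-vertical branch we have $d\pi=kt^{k-1}dt+O(|t|^k)$. Hence the critical points are isolated, and finite in number.

\smallskip
\emph{Step 2: straightening the pencil.} Let $\chi$ be a cutoff function equal to $1$ near $0$. Near each critical point, replace $\pi$ by $\pi'=\pi-\chi(r/\delta)\eta$. As $\delta\to0$, the map $\pi'$ tends to $\pi$ in $C^1$, and the estimate for the derivative along the branches holds uniformly in $\delta$. For small $\delta$, therefore, $\pi'$ is a sphere bundle with section $E$. The curve $\widetilde C$ has the same vertical components and critical points as before, and $\pi'=z$ near each critical point. In $\CP^2\setminus\{p\}$, the tangent planes of the new fibers are uniformly close to $J$-complex lines.

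\smallskip
\emph{Step 3: identification with $\FF_1$.} Use the holomorphic chart at $p$ and the affine chart at $o$ to identify both neighborhoods with a ball in $\CC^2$. Choose smoothly a complementary line for each line in $\CC^2$, with the choice locally constant near the critical points on $E$. For small $v\neq0$, let $\Phi(v)$ be the projection of $v$ to the line $\pi'(v)$ along the complement of $\CC v$. In blow-up coordinates $v=w(1,z)$, we have
\[
\Phi(v)=v+w\,\theta(z,w),
\]
where $\theta$ is smooth, vanishes on $E$, and is holomorphic near the critical points on $E$.

Thus $\Phi$ lifts to a diffeomorphism between neighborhoods of the exceptional curves. The lift takes $\pi'$ to the standard ruling and is biholomorphic near $\widetilde C\cap E$. The group of diffeomorphisms of a disk fixed near its boundary is contractible, so the lift extends to a fiber-preserving diffeomorphism $X\to\FF_1$. The image $B$ of $\widetilde C$ is a Hurwitz curve. We also write $\Phi$ for the induced homeomorphism of $\CP^2$.

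The map $\Phi$ need not be smooth at $p$, and we correct this as follows. The displayed formula gives $\Phi(v)-v=O(|v|^2)$ and $d\Phi-\mathrm{id}=O(|v|)$. Hence, for small $\delta'$, the maps
\[
\Psi_s(v)=v+s\,\chi(|v|/\delta')\,(\Phi(v)-v),\qquad 0\leq s\leq1,
\]
are $C^1$-close to the identity. They are smooth away from $p$, and their lifts preserve $E$ and are biholomorphic near $\widetilde C\cap E$. So $\Psi_s(C)$ is holomorphic near $p$ with constant topological type, and is a symplectic isotopy. The map $\Theta=\Phi\circ\Psi_1^{-1}$ is a smooth diffeomorphism of $\CP^2$. It is holomorphic near $p$ and takes $\Psi_1(C)$ to $B$.

\smallskip
\emph{Step 4: comparison of symplectic forms.} The form $\omega'=\Theta_*\omega$ is cohomologous to $\omega$. It is positive on the lines through $o$ and tames the standard complex structure near $o$. Put $\Omega_t=(1-t)\omega'+t\omega_\varepsilon$.

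Near $o$, these forms are tame. Elsewhere $\omega'\wedge\pi^*\omega_S>0$, so $\omega'\wedge\omega_\varepsilon>0$ for small $\varepsilon$. Hence every $\Omega_t$ is symplectic. The curve $B$ is symplectic for $\omega'$ and, by Lemma~\ref{lrescale}, for $\omega_\varepsilon$, with the same charts at its singular points. So it is symplectic for every $\Omega_t$.

Moser's theorem gives an isotopy $g_t$ with $g_0=\mathrm{id}$ and $g_t^*\Omega_t=\omega'$. Then $\Theta^{-1}g_t^{-1}(B)$ is a symplectic isotopy starting at $\Psi_1(C)$. Its final curve is carried to $R_\varepsilon(B)$ by the symplectomorphism $R_\varepsilon g_1\Theta$, which is symplectically isotopic to the identity.
\end{proof}

\subsection{Constraints on the elliptic fibers}\label{sselliptic}

We first remove unnecessary tangencies with the fibers. Call a normal Hurwitz curve $B$ \emph{generic} if the following holds for each fiber $F\not\subseteq B$ and each $q\in B\cap F$. Either $(B\cdot F)_q$ equals the multiplicity of $B$ at $q$, or $q$ is a smooth point outside $E$ and $(B\cdot F)_q=2$.

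\begin{lemma}\label{lgeneric}
Every normal Hurwitz curve is Hurwitz isotopic to a generic one.
\end{lemma}

\begin{proof}
Suppose that the condition fails at $q$. Take holomorphic fibered coordinates $(x,w)$ centered at $q$, with $E=\{w=0\}$ if $q\in E$. Over a small disk, apply $(x,w)\mapsto(x+sw,w)$ to the sheets through $q$, for small $s$. Near the boundary of the disk, the old and new sheets are nearby systems of disjoint graphs, and we interpolate between them. The shear is biholomorphic and preserves $E$, so this is a Hurwitz isotopy through normal curves.

For small $s\neq0$, the fiber is transverse to the tangent cone at $q$. New tangencies arise at the smooth points outside $E$ where $dx/dw=-s$. They are simple, because $-s$ is not a critical value of $dx/dw$ on any of the branches. We repeat this at each $q$.
\end{proof}

Now let $B\subseteq\FF_1$ be generic, of fiber degree three and of degree $d$ in $\CP^2$. Let $l$ be the number of fibers contained in $B$, and let $B'$ be the union of the other components. Near the fiber $F_z$ over $z\in Z$, the curve $B'$ has an equation
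\[
a_0y^3+a_1y^2+a_2y+a_3=0,
\]
where the $a_i(x)$ are holomorphic and have no common zero. Put $m_z=\ord a_0$. This is the local intersection number of $B'$ with $E$, or equivalently the multiplicity of the line $F_z$ in the tangent cone of $B'$ at $o$. Thus $\sum m_z=d-3-l$.

The substitution $Y=a_0y$ does not change $f$ and gives the monic polynomial
\[
P=Y^3+a_1Y^2+a_0a_2Y+a_0^2a_3.
\]
Let $\delta_z$ be the order of its discriminant. Put $\lambda_z=\delta_z+6$ if $F_z\subseteq B$, and $\lambda_z=\delta_z$ otherwise.

\begin{lemma}\label{lcount}
The following statements hold:
\begin{description}
\item[(i)] We have $\sum_z\lambda_z=6(d-2)$ and $\delta_z\geq2m_z$.
\item[(ii)] If $z$ is elliptic and $F_z\not\subseteq B$, then either $m_z\geq3$, or $F_z\setminus E$ contains a triple point of $B$ with a single tangent.
\item[(iii)] If $z$ is elliptic, then $\lambda_z\geq8$. Moreover, $\lambda_z$ is congruent modulo six to $2$ for weight one, to $4$ for weight two, and to $3$ for order two.
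\end{description}
\end{lemma}

\begin{proof}
The product $\prod_{i<i'}(y_i-y_{i'})^2$ is a nowhere vanishing section of $\OO(6)$ on $S\setminus Z$, with order $\delta_z-6m_z$ at $z$. Hence $\sum\delta_z=6+6(d-3-l)$. Also, the discriminant of $P$ is $a_0^2$ times that of the original cubic. This proves \textbf{(i)}.

Let $z$ be elliptic with $F_z\not\subseteq B$. If $P(0,Y)$ had no triple root, the local braid would be a power of a half-twist, which is impossible. Likewise, $P=0$ cannot have a triple point with at least two distinct tangents: translating the roots and dividing them by $x$ would reduce to the previous case without changing $f$. If $m_z=0$, then the triple root is a triple point by genericity, and so it has a single tangent.

If $m_z>0$, the triple root forces $a_1(0)=0$. With $w=1/y$, the curve is $a_0+a_1w+a_2w^2+a_3w^3=0$, and it meets $F_z$ at $w=0$ with intersection number at least two. Genericity gives $m_z\geq2$, so $P=0$ has a triple point at the origin. If $m_z=2$, genericity also gives $a_2(0)\neq0$. The tangent cone of $P=0$ is then $Y(Y^2+\alpha xY+\beta x^2)$ with $\beta\neq0$, which is not a cube. Hence $m_z\geq3$, proving \textbf{(ii)}.

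In both cases $P=0$ has a triple point, so $\delta_z\geq6$. Thus $\lambda_z\geq6$ at every elliptic point. The number $\delta_z$ is the exponent sum of the local braid of $P$, so its residue modulo six is the class of the local monodromy in $H_1(\Gamma)=\ZZ/6$. An element of order two has class $3$. For $Y^3+xY+x$, the discriminant has order two and $j\circ f$ has a simple zero. So weight one has class $2$, and weight two has class $4$. This proves \textbf{(iii)}.
\end{proof}

\subsection{The proofs of the main results}\label{ssproofs}

\begin{proof}[Proof of Theorem~\ref{tmult}]
Call a singular point \emph{preferred} if it has type $(3,5)$, or if it consists of an ordinary cusp and a component of degree one tangent to it. These are triple points. If $d=6$, $m=3$ and $C$ has a preferred point, we replace $p$ by such a point.

Let $B$ be given by Proposition~\ref{ppencil}. By Lemma~\ref{lrescale}, it suffices to find a Hurwitz isotopy from $B$ to an algebraic curve. By Lemmas~\ref{lnormal} and~\ref{lgeneric}, we may assume that $B$ is generic. Case \textbf{(i)} follows from Theorem~\ref{talg}. In the other cases, we must check that the monodromy is realizable. In case \textbf{(iii)}, there are no elliptic points by Lemma~\ref{lcount}\textbf{(ii)}, so Theorem~\ref{treal} applies.

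In case \textbf{(ii)}, we have $\sum\lambda_z\leq24$. By Lemma~\ref{lcount}\textbf{(iii)}, there are at most three elliptic points, and if there are three, they all have weight one. So Theorem~\ref{treal} applies unless there are exactly two elliptic points and both have weight two. Suppose that this happens. Then $d=6$, both points have $\lambda_z=10$, and the remaining $\lambda_z$ add up to $4$.

At either of the two points the roots are permuted cyclically. So $B'$ has a single branch over $z$, which meets $F_z$ at a point $q$. There are two possibilities.
\begin{itemize}
\item Suppose that $q\notin E$. Then $m_z=0$, and the roots minus their mean have order $\delta_z/6$. If $\delta_z=10$, then $q$ has type $(3,5)$. If $\delta_z=4$, then $F_z\subseteq B$, and $B'$ has an ordinary cusp tangent to $F_z$. In both cases $q$ is preferred.
\item Suppose that $q\in E$. Then the roots $y_i$ have order $-m_z/3$, and the roots of $P$ have order $2m_z/3$. So $\delta_z\geq4m_z$, with equality if $3\nmid m_z$. As $\delta_z\in\{4,10\}$, we obtain $m_z=1$, $\delta_z=4$ and $F_z\subseteq B$. The branch and the line together contribute two to the multiplicity at $o$.
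\end{itemize}
The multiplicity at $o$ is three, so the second possibility occurs at most once. Hence $C$ has a preferred point, and so $p$ is preferred.

Let $z$ be the tangent direction of $B$ at $o$. Either $m_z=3$, or $m_z=2$ and $F_z\subseteq B$. In both cases $\lambda_z\geq6$, by Lemma~\ref{lcount}\textbf{(i)}. Since $m_z\geq2$, the point $z$ is not one of the two elliptic points. This contradicts the fact that the remaining $\lambda_z$ add up to $4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tfive}]
If $d\leq4$, apply Theorem~\ref{tmult} at any point of the curve. If $d=5$ and the curve is singular, apply it at a singular point. Smooth symplectic curves of degree at most $17$ are isotopic to algebraic curves by~\cite{ST}. This proves the first assertion.

Isotopies preserve the combinatorial type. Conversely, reduced algebraic curves of degree at most five with the same combinatorial type are joined by an equisingular family of algebraic curves~\cite{Deg1}, and such a family is a symplectic isotopy.
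\end{proof}

\section{A non-algebraic symplectic curve of degree seven}\label{sseptic}

In this section, we show that two elliptic points of weight two give a real obstruction in degree seven. As in Orevkov's example, the curve comes from a local modification of an algebraic one. We detect it with a winding number invariant of the kind used for smooth plane curves in~\cite{Sal}.

\begin{lemma}\label{lloop}
There is an irreducible symplectic septic $C$ with exactly three singular points, of types $(4,5)$, $(3,5)$ and $(3,5)$, whose normalization is a torus. It admits a symplectic isotopy to itself whose action $A$ on the first homology of this torus satisfies $\det(A-1)=3$.
\end{lemma}

\begin{proof}
We start from a known rational cuspidal septic (see~\cite{GK}), which we parametrize by
\[
[z_0:z_1:z_2]=[\,1-t+t^2:t^3:t^6(1+t)\,].
\]
At $t=\infty$ it has a singularity of type $(4,5)$ at $o$. Since $z_0z_2-z_1^2-z_1z_2=-t^{10}$, it has a singularity of type $(3,10)$ at $t=0$. Their delta invariants add up to $6+9=15$, so there are no other singularities.

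Put $x=z_1/z_0$. Near the fiber $x=0$, after subtracting the mean of the roots, the curve is $Y^3+g_2(x)Y+g_3(x)=0$ with $\ord g_2\geq7$ and $\ord g_3=10$. Fix a small $r>0$. Choose smooth functions $\beta$ and $\chi$ with values in $[0,1]$ as follows: $\beta=0$ for $|x|\leq2r$ and $\beta=1$ near $|x|=3r$, while $\chi=1$ for $|x|\leq r$ and $\chi=0$ for $|x|\geq2r$. For $|b|=r/2$, replace the curve over $|x|\leq3r$ by
\[
Y^3+\beta(x)g_2(x)\,Y+x^{-5}\bigl(x-b\chi(x)\bigr)^5g_3(x)=0.
\]
Since $|g_2|^3$ is much smaller than $|g_3|^2$, the discriminant vanishes in this disk only at $x=0$ and $x=b$. Over each of these points there is a singularity of type $(3,5)$. As $b$ goes around its circle we obtain a closed Hurwitz isotopy, which becomes symplectic after rescaling by Lemma~\ref{lrescale}.

In the normalization, the disk over $|x|\leq r$ has been replaced by the one-holed torus $v^3=x(x-b)$. Multiplication of $b$ by $e^{i\vartheta}$ is covered by $(x,v)\mapsto(e^{i\vartheta}x,e^{2i\vartheta/3}v)$. At $\vartheta=2\pi$, this is a nontrivial deck transformation of the triple cover. Its eigenvalues on homology are the two primitive cube roots of unity, so $\det(A-1)=3$.
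\end{proof}

We now define the invariant. Let $C$ be a singular irreducible symplectic septic, with smooth part $C^\circ$, and let $U$ be the complement of its singular points in $\CP^2$. The closed oriented submanifold $C^\circ\subseteq U$ defines a smooth line bundle on $U$, which is isomorphic to $\OO(7)$ and restricts to the normal bundle of $C^\circ$. The canonical bundle of a tame almost complex structure preserving $TC^\circ$ is isomorphic to $\OO(-3)$. Adjunction therefore gives an isomorphism
\begin{equation}\label{eadj}
T^*C^\circ\cong\OO(4)|_{C^\circ},
\end{equation}
which is well defined up to homotopy because $H^1(U;\ZZ)=0$.

Choose a nowhere vanishing smooth section $s$ of $\OO(1)$ on the open surface $C^\circ$. Then $s^4$ defines a framing of $C^\circ$. For an oriented immersed loop $\gamma\subseteq C^\circ$, let $W(\gamma)\in\ZZ/4$ be its winding number in this framing. Changing $s$ changes the winding number by a multiple of four, so $W$ is well defined. The same construction works over $[0,1]$ for a symplectic isotopy. Hence $W(\gamma)$ is constant when $\gamma$ is carried along such an isotopy.

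\begin{proof}[Proof of Theorem~\ref{tseptic}]
Suppose that the curve of Lemma~\ref{lloop} is symplectically isotopic to an algebraic curve $D$. The normalization $\Sigma$ of $D$ is an elliptic curve. Let $p\in\Sigma$ lie over the point of type $(4,5)$, let $q_1,q_2$ lie over the points of type $(3,5)$, and let $H$ be the class of a line section. The delta invariants are $6$, $4$ and $4$, so the Poincar\'e residue gives
\[
K_\Sigma\cong\OO_\Sigma(4H-12p-8q_1-8q_2)=M^{\otimes4},\qquad M=\OO_\Sigma(H-3p-2q_1-2q_2).
\]
Over the smooth part of $D$, this is the isomorphism~\eqref{eadj}.

We first show that $M$ is trivial. Let $\alpha$ be a nowhere vanishing holomorphic $1$-form on $\Sigma$. The monodromy of its local fourth roots in $M$ is a homomorphism $\theta:H_1(\Sigma)\to\ZZ/4$. The winding number of the function $\alpha/s^4$ along a loop is congruent modulo four to the value of $\theta$ on it. An essential simple closed curve $\gamma$ on a flat torus has winding number zero with respect to $\alpha$. Hence $W(\gamma)=\pm\theta([\gamma])$ for every such $\gamma$ avoiding $p,q_1,q_2$, where the sign depends only on conventions.

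Conjugating the closed isotopy of Lemma~\ref{lloop} by the isotopy to $D$ gives a closed isotopy of $D$. Invariance of $W$ yields $\theta\circ(A-1)=0$. Since $\det(A-1)=3$ is invertible modulo four, we get $\theta=0$. Thus $\alpha$ has a global fourth root, and $M$ is holomorphically trivial.

On the other hand, consider the three lines joining pairs of singular points of $D$. By B\'ezout's theorem, they cut out the divisors
\[
4p+3q_1,\qquad 4p+3q_2,\qquad 3q_1+3q_2+q
\]
for some $q\in\Sigma$. We have $q\neq p$, since a line through all three singular points would meet $D$ with multiplicity at least ten. Adding the three divisors gives $3H\sim8p+6q_1+6q_2+q$, that is, $M^{\otimes3}\cong\OO_\Sigma(q-p)$. This bundle is nontrivial on an elliptic curve, which is a contradiction.

For $d>7$, add $d-7$ ordinary fibers outside the modified disk before rescaling. The resulting symplectic curve has multiplicity $d-3$ at $o$. An isotopy to an algebraic curve would restrict to one of its septic component, and so cannot exist.
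\end{proof}

\begin{thebibliography}{99}

\bibitem{Dat} A.~Datta, \emph{The complete classification of isotopy classes of degree three symplectic curves in $\CP^2$ via a novel algebraic theory of braid monodromy}, arXiv:2303.05281.

\bibitem{Deg1} A.~Degtyarev, \emph{Isotopic classification of complex plane projective curves of degree 5}, Leningrad Math. J. 1 (1990), 881--904.

\bibitem{Deg2} A.~Degtyarev, \emph{Hurwitz equivalence of braid monodromies and extremal elliptic surfaces}, Proc. London Math. Soc. 103 (2011); arXiv:0911.0278.

\bibitem{Edm} A.~Edmonds, \emph{Deformation of maps to branched coverings in dimension two}, Ann. of Math. 110 (1979).

\bibitem{Fra} S.~Francisco, \emph{Symplectic isotopy problem for cusp curves}, preprint, 2005.

\bibitem{GK} M.~Golla and F.~K\"utle, \emph{Symplectic isotopy of rational cuspidal sextics and septics}, arXiv:2008.10923.

\bibitem{GS} M.~Golla and L.~Starkston, \emph{The symplectic isotopy problem for rational cuspidal curves}, Compos. Math. 158 (2022); arXiv:1907.06787.

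\bibitem{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{KMMW} S.~Kamada, Y.~Matsumoto, T.~Matumoto and K.~Waki, \emph{Chart description and a new proof of the classification theorem of genus one Lefschetz fibrations}, J. Math. Soc. Japan 57 (2005).

\bibitem{KK} V.~Kharlamov and Vik.~S.~Kulikov, \emph{On braid monodromy factorizations}, Izv. Math. 67 (2003); arXiv:math/0302113.

\bibitem{Kod} K.~Kodaira, \emph{On compact analytic surfaces II}, Ann. of Math. 77 (1963).

\bibitem{McD} D.~McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{Moi} B.~Moishezon, \emph{Complex surfaces and connected sums of complex projective planes}, with an appendix by R.~Livn\'e, Lecture Notes in Math. 603, Springer, 1977.

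\bibitem{Ore} S.~Yu.~Orevkov, \emph{Riemann existence theorem and construction of real algebraic curves}, Ann. Fac. Sci. Toulouse Math. 12 (2003).

\bibitem{Sal} N.~Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. 216 (2019).

\bibitem{Ser} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{She} V.~Shevchishin, \emph{On the local Severi problem}, Int. Math. Res. Not. (2004).

\bibitem{ST} B.~Siebert and G.~Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005).

\bibitem{Zha} Y.~Zhang, \emph{Classification of torus fibrations over $S^2$ up to fibre sum stabilisation}, arXiv:2304.09562.

\end{thebibliography}
\end{document}
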